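\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[text={6in,8.5in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\H{\mathbb{H}}
\def\Sph{\mathbb{S}}
\def\O{\mathcal{O}}
\def\tR{\tilde{\mathbb{R}}}
\def\tC{\tilde{\mathbb{C}}}
\def\Ups{\Upsilon}
\def\pin{\operatorname{Pin}(2)}
\def\swf{\operatorname{SWF}}
\def\Hom{\operatorname{Hom}}
\def\id{\operatorname{id}}
\def\hyp{\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)}

\begin{document}

\title[Additive $10/8$-type inequalities]{Additive $10/8$-type inequalities for spin four-manifolds with boundary}
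\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using Morava $E$-theory of the Seiberg--Witten Floer spectrum, we extend Manolescu's relative $10/8$ inequality to a family of inequalities indexed by a rational number $t\geq1$. The correction terms can be taken to be homomorphisms on the homology cobordism group. The one for $t=1$ stays within distance $3$ of Manolescu's invariant $\kappa$, which is therefore a quasimorphism. We compute the homomorphisms for all Seifert homology spheres. For connected sums of these, the new bounds can exceed the K-theoretic ones by arbitrarily large amounts, and they are asymptotically the best that the Floer homotopy type allows.
\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth, compact, oriented, spin four-manifold $W$, and set
$$p=-\sigma(W)/8,\qquad q=b_2^+(W).$$
For example, the intersection form could be $p(-E_8)\oplus q\hyp$ with $p\geq0$. When $W$ is closed and $q>0$, Matsumoto's $11/8$ conjecture \cite{Mat} predicts that $q\geq 3p/2$, and Furuta \cite{Fur} proved that $q\geq p+1$. Hopkins, Lin, Shi and Xu \cite{HLSX} found the exact reach of Furuta's method: for $p\geq4$ it allows the constant $1$ to be replaced by $2$, $3$ or $4$, according to $p$ mod $16$, and by nothing larger.

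Suppose instead that $W$ is a cobordism from $Y_0$ to $Y_1$, both oriented integral homology spheres. Manolescu \cite[Theorem 1.1 and its proof]{Man14} used $\pin$-equivariant K-theory to construct an integer lift $\kappa$ of the Rokhlin invariant such that
\begin{equation}\label{eq:man}
\kappa(Y_1)+2\lceil q/2\rceil\geq\kappa(Y_0)+p.
\end{equation}
Related results were found independently by Furuta and Li \cite{FL}. J.~Lin \cite{JLin} refined \eqref{eq:man} with KO-theory. More recently, Hakamada \cite{Hak} carried the bounds of \cite{HLSX} over to almost-rational plumbed boundaries, and Ue \cite{Ue26} treated orbifolds with boundary. These inequalities all trade $p$ against $q$ at the rate of one to one, and they differ in the additive term. The inequalities that come from $\pin$-equivariant Floer homology \cite{Man16,FLin} require $q\leq2$. (Instanton homology constrains indefinite cobordisms in a different way \cite{DLM}, which we do not discuss.) A further difficulty is that $\kappa$ is not additive. It has been computed only for special connected sums \cite{DSS}.

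In this paper we show that \eqref{eq:man} is the first member of a family of inequalities with different slopes, and that the failure of additivity is uniformly bounded.

\begin{theorem}\label{thm:main1}
For each rational $t\geq1$ there are a constant $C_t$ and an invariant $\kappa_t(Y)\in\Q$ of oriented homology spheres such that:
\begin{enumerate}[(i)]
\item $\kappa_1=\kappa$ and $C_1=4$;
\item every smooth spin cobordism $W$ from $Y_0$ to $Y_1$ satisfies
$$\kappa_t(Y_1)+2t\lceil q/2\rceil\geq\kappa_t(Y_0)+p;$$
\item for all $Y_0$ and $Y_1$,
$$\kappa_t(Y_0)+\kappa_t(Y_1)-C_t\leq\kappa_t(Y_0\#Y_1)\leq\kappa_t(Y_0)+\kappa_t(Y_1).$$
\end{enumerate}
\end{theorem}

In particular, $0\leq\kappa(Y)+\kappa(-Y)\leq4$ for every $Y$. The lower bound is due to Manolescu, and the upper bound was proved for Seifert spaces by Ue \cite{Ue22}. Passing to a limit removes both the defect $C_t$ and the rounding in (ii). Write $nY$ for the connected sum of $n$ copies of $Y$, and $\Theta^3_\Z$ for the homology cobordism group.

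\begin{theorem}\label{thm:main2}
For each rational $t\geq1$, the limit $\Ups_t(Y)=\lim_{n\to\infty}\kappa_t(nY)/n$ exists and defines a homomorphism $\Ups_t:\Theta^3_\Z\to\R$. Every smooth spin cobordism $W$ from $Y_0$ to $Y_1$ satisfies
\begin{equation}\label{eq:main}
\Ups_t(Y_1)+tq\geq\Ups_t(Y_0)+p.
\end{equation}
Moreover, $\Ups_t\leq\kappa_t\leq\Ups_t+C_t$, and $\Ups_1\leq\kappa\leq\Ups_1+3$.
\end{theorem}

Here is the idea of the construction. The invariant $\kappa$ measures the $2$-adic valuations of characters at the element $j\in\pin$, which has order four. We replace K-theory by a cohomology theory whose formal group has larger height. The role of $j$ is then played by a point $\xi$ of order four on the formal group, and we can arrange that the valuation of $2\xi$ is $2t$ times that of $\xi$. This ratio produces the slope in \eqref{eq:main}. Additivity comes from the self-duality of such theories on classifying spaces of finite groups.

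Restriction to the subgroup $\langle j\rangle$ has been used in this subject before; see \cite{Stolz} and the account in \cite{HLSX}. The interpretation of torsion points as characters is due to Hopkins, Kuhn and Ravenel \cite{HKR}. The limit in Theorem~\ref{thm:main2} is modeled on Stoffregen's theorem \cite{Sto} that the homological invariants $\alpha,\beta,\gamma$ homogenize to the Fr{\o}yshov invariant $\delta$. The notation is borrowed from the concordance homomorphisms of \cite{OSS}.

We can compute $\Ups_t$ for almost-rational (AR) plumbed homology spheres \cite{Nem05}. This class contains every Seifert homology sphere, oriented as the boundary of a negative definite plumbing. An AR sphere has a graded root with an involution $J$. We call half of the grading of a vertex its \emph{height}, normalized so that the highest leaf has height $\delta(Y)$. The highest $J$-invariant vertex then has height $-\bar\mu(Y)$, where $\bar\mu$ is the Neumann--Siebenmann invariant \cite{DM}.

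\begin{theorem}\label{thm:AR}
Let $Y$ be an AR homology sphere. For a leaf $v$ of its graded root, let $a(v)$ be the height of $v$, and let $b(v)$ be the height of the highest $J$-invariant vertex at or below $v$. Then
$$\Ups_t(Y)=\max_v\ \min\{a(v),\,b(v)+t\}.$$
\end{theorem}

Thus $\Ups_t(Y)=\delta(Y)$ for large $t$. On AR spheres the numbers $\Ups_t$ are determined by $\delta$ and the homomorphisms of \cite{DHST}; what is new is that they constrain indefinite cobordisms.

\begin{corollary}\label{cor:sums}
If $Y_1,\dots,Y_n$ are AR homology spheres whose graded roots have no $J$-invariant leaf, then
$$\kappa(Y_1\#\cdots\#Y_n)=2\lceil n/2\rceil-\textstyle\sum_i\bar\mu(Y_i).$$
\end{corollary}

Dai, Sasahira and Stoffregen \cite{DSS} obtained this equality when $n$ is even and each $Y_i$ is of projective type with $\delta+\bar\mu\geq2$.

For the next application, let $B_k=\Sigma(2,4k-1,16k-5)$, $k\geq1$. Theorem~\ref{thm:AR} gives $\Ups_t(B_k)=\min(t,k)$. If $Y$ has Rokhlin invariant zero, its \emph{bounding genus} $|Y|$ is the least $q$ such that $Y$ bounds a smooth spin four-manifold with form $q\hyp$; compare \cite{Mat}.

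\begin{corollary}\label{cor:genus}
$(a)$ For all $k_1,\dots,k_n$ we have $|B_{k_1}\#\cdots\#B_{k_n}|=n$.

$(b)$ Let $Z=B_1\#B_3\#(-B_2)\#(-B_2)$. Every smooth spin four-manifold with boundary $nZ$ satisfies $2q\geq p+n$, so $|nZ|\geq n/2$. On the other hand, $\kappa(\pm nZ)\in\{0,2\}$ and $\delta(nZ)=0$ for all $n$.

$(c)$ If $Y=n_1B_1\#\cdots\#n_NB_N$ with $n_k\in\Z$, then $\max_k|n_k|/4k\leq|Y|\leq\sum_k|n_k|$. Hence the bounding genus metric contains a quasi-isometric copy of $\Z^N$ for every $N$.
\end{corollary}

In (b), the lower bounds on $|nZ|$ given by the invariants of \cite{Man14} and \cite{JLin} stay bounded as $n$ grows.

It is natural to ask whether more can be extracted from the Floer spectrum $\swf(Y)$. A spin filling of $Y$ gives a map $S^{(p/2)\H}\to\Sigma^{q\tR}\swf(Y)$ which is \emph{local}, meaning an equivalence on the fixed points of all subgroups not contained in $S^1$. For connected sums of AR spheres, the inequalities \eqref{eq:main} turn out to be the only asymptotic obstructions to such maps.

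\begin{theorem}\label{thm:optimal}
Let $Y$ be a connected sum of AR homology spheres, with arbitrary orientations, and let $p,q\in\Z$. The following are equivalent:
\begin{enumerate}[(i)]
\item $\Ups_t(Y)+tq\geq p$ for all rational $t\geq1$;
\item there are integers $q_n$ with $q_n/n\to q$, and local maps $S^{np\H}\to\Sigma^{2q_n\tR}\swf(2nY)$.
\end{enumerate}
\end{theorem}

We do not know whether an analogue of Theorem~\ref{thm:optimal} holds for every homology sphere. Our results also give nothing new for closed manifolds, and they do not recover the bounded improvements in \cite{HLSX,JLin,Hak}. An inequality like \eqref{eq:main} with $t=2/3$ would imply the $11/8$ conjecture, but no slope $t<1$ can be obtained from local maps; see Remark~\ref{rem:range}.

\section{Equivariant Morava $E$-theory}\label{sec:E}

\subsection{Background}
We work with genuine equivariant spectra. We write $DX$ for the Spanier--Whitehead dual of $X$. The one-point compactification and the unit sphere of a representation $V$ are denoted $S^V$ and $S(V)$.

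\begin{fact}[\cite{GH}, \cite{Ang}]\label{fact:E}
For $h\geq1$, Morava $E$-theory $E_h$ at the prime $2$ is a $K(h)$-local commutative ring spectrum with
$$\pi_*E_h=\Z_2[[u_1,\dots,u_{h-1}]][u^{\pm1}],\qquad |u|=2.$$
It has a complex orientation whose $2$-series $[2](x)$ is the formal sum of $2x$, $u_1x^2,\dots,$ $u_{h-1}x^{2^{h-1}}$ and $x^{2^h}$. The spectrum $E_1$ is $2$-adic K-theory. The quotient of $E_h$ by a regular sequence in $\pi_0E_h$ admits the structure of an associative ($A_\infty$) $E_h$-algebra.
\end{fact}

From now on $E$ is such a quotient, for which $\O=\pi_0E$ is a discrete valuation ring, finite and free over $\Z_2$. For a compact Lie group $\Gamma$ and a finite $\Gamma$-spectrum $X$, put
$$E_0^\Gamma(X)=\pi_0(E\wedge X)^{h\Gamma}.$$
If $X$ is a pointed space, $E_0^\Gamma(DX)$ is the reduced $E$-cohomology of its Borel construction. These groups are modules over $E_h^0(B\Gamma)$, and there are bilinear products $E_0^\Gamma(X)\times E_0^\Gamma(X')\to E_0^\Gamma(X\wedge X')$. We will not need $E$ to be commutative.

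\begin{fact}\label{fact:thom}
For a complex representation $V$ there is a Thom isomorphism $E_0^\Gamma(\Sigma^VX)\cong E_0^\Gamma(X)$. It turns the inclusion $X\to\Sigma^VX$ into multiplication by the Euler class $e(V)$.
\end{fact}

\begin{fact}[\cite{HS,Kuhn}]\label{fact:tate}
If a finite group $\Gamma$ acts on a $K(h)$-local spectrum $M$, then the norm map $M_{h\Gamma}\to M^{h\Gamma}$ is a $K(h)$-equivalence.
\end{fact}

\begin{fact}[{\cite[IV.4.1]{EKMM}}]\label{fact:uct}
For an $E$-module $M$, the map $\pi_0\Hom_E(M,E)\to\Hom_\O(\pi_0M,\O)$ is surjective. Indeed, $\pi_*E=\O[u^{\pm1}]$ is a graded principal ideal domain, so the universal coefficient spectral sequence collapses.
\end{fact}

\subsection{The subgroup of order four}
Let $G=\pin=S^1\cup jS^1\subset\H$, and let $T=S^1$ and $C_4=\langle j\rangle$. We use the representation $\H$ of $G$, the sign representation $\tR$ of $G/T$, and its complexification $\tC$.

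Let $x$ be the Euler class of a faithful character of $C_4$. Then
$$R:=E^0(BC_4)=\O[[x]]/([4](x))$$
is free of finite rank over $\O$, and $R[1/2]$ is a product of fields; see \cite{HKR}. The groups $E_0^{C_4}(X)$ are finitely generated $R$-modules. In $R$ we have
$$e:=e(\tC)=[2](x),\qquad e(\H)=x\cdot[-1](x).$$
Since $e$ is nilpotent modulo $2$, the ring $K=R[e^{-1}]$ is a direct factor of $R[1/2]$. Its field factors correspond to the points of exact order four on the formal group.

\begin{lemma}\label{lem:choice}
For each rational $t\geq1$ we can choose $E$, a root $\xi\in\overline{\Q}_2$ of $[4](x)$, and a positive multiple $\nu$ of the $2$-adic valuation, such that $\nu(\xi)=1$ and $\nu([2](\xi))=2t$.
\end{lemma}

\begin{proof}
Normalize $\nu$ by $\nu(2)=4t-2$. For $t=1$, take $2$-adic K-theory, with $x=1-L$ for a faithful character $L$, and $\xi=1-i$.

For $t>1$, write $(t-1)/(2t-1)=a/b$ with $a,b$ positive integers, and choose $h\geq3$ with $2^{h-1}>2t$. Let $E$ be the quotient of $E_h$ by the regular sequence
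$$u_1-u_{h-1}^a,\quad u_2,\ \dots,\ u_{h-2},\quad u_{h-1}^b-2.$$
Then $\O=\Z_2[2^{1/b}]$ and $\nu(u_1)=2t-2$. Write $[2](x)=\sum c_ix^i$. We have $c_1=2$, $c_2\equiv u_1$ mod $2$, and $c_i\in(2,u_1)$ for $i<2^{h-1}$. Therefore
$$\nu(c_1)=4t-2,\qquad\nu(c_2)=2t-2,\qquad\nu(c_i)>2t-i\ \text{ for }i\geq3.$$
The Newton polygon of $[2](x)$ shows that it has a root $\eta$ with $\nu(\eta)=2t$. The Newton polygon of $[2](x)-\eta$ begins with the segment from $(0,2t)$ to $(2,2t-2)$, so this series has a root $\xi$ with $\nu(\xi)=1$.
\end{proof}

Fix such data for each $t$. Let $F$ be the field factor of $K$ corresponding to $\xi$. We view $F\subset K\subset R[1/2]$ as direct factors, and we extend $\nu$ to $K$ by projecting to $F$. Then $\nu\geq0$ on $R$, and
\begin{equation}\label{eq:euler}
\nu(e(\tC))=2t,\qquad\nu(e(\H))=2.
\end{equation}
As $R$ is a lattice in $R[1/2]$, there is a constant $c\in\nu(F^\times)$ with
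\begin{equation}\label{eq:c}
\{z\in F\mid\nu(z)\geq c\}\subset R.
\end{equation}
For $t=1$ we have $K=F=\Q_2(i)$ and $R\cap F=(1-L^2)R$, so we take $c=2$.

The class $e$ restricts to zero on the proper subgroups of $C_4$. Inverting it therefore kills all cells except the fixed ones, which gives the usual localization theorem.

\begin{fact}\label{fact:loc}
If $X$ is finite, an equivalence between its geometric fixed points $\Phi^{C_4}X$ and $S^0$ determines an isomorphism $E_0^{C_4}(X)[e^{-1}]\cong K$. It is natural, and compatible with products.
\end{fact}

The coset space $G/C_4$ is a circle with tangent representation $\tR$. The element $j$ reflects this circle, fixing the cosets of $1$ and $i$, and conjugation by $i$ inverts $C_4$. Write $r\mapsto\bar r$ for the resulting involution of $R$ and of $K$.

\begin{fact}[\cite{LMS}, \cite{Fes}]\label{fact:transfer}
For $G$-spectra $X$, the Wirthm\"uller isomorphism gives a natural $E_h^0(BG)$-linear transfer
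$$\tau:E_0^{C_4}(\Sigma^{\tR}X)\to E_0^G(X).$$
Its composite with the map induced by $X\to\Sigma^{\tR}X$ is the Becker--Gottlieb transfer. By the double coset formula, the Becker--Gottlieb transfer of $r\in R$ restricts on $C_4$ to $r+\bar r$ minus a class induced from $\{\pm1\}$. The induced class is annihilated by $e$.
\end{fact}

We also need a duality statement. For $\beta\in E_0^{C_4}(X)$ and $y\in E_0^{C_4}(DX)$, let $\beta\cdot y\in R$ be their product followed by evaluation.

\begin{lemma}\label{lem:duality}
If $X$ is finite, then every $R$-linear map $\phi:E_0^{C_4}(X)\to R$ has the form $\beta\mapsto\beta\cdot y$ for some $y\in E_0^{C_4}(DX)$.
\end{lemma}

\begin{proof}
The spectra $E$ and $E\wedge X$ are finite $E_h$-modules, so they are $K(h)$-local. By Fact~\ref{fact:tate}, the collapse map $E_{hC_4}\to E$ extends along the norm to an $E$-module map $E^{hC_4}\to E$. Let $\theta:R\to\O$ be its effect on $\pi_0$. The same fact gives
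$$E_0^{C_4}(DX)=\pi_0\Hom_E\bigl((E\wedge X)_{hC_4},E\bigr)\cong\pi_0\Hom_E\bigl((E\wedge X)^{hC_4},E\bigr).$$
By naturality of the norm, the map corresponding to $y$ acts on $\pi_0$ by $\beta\mapsto\theta(\beta\cdot y)$. By Fact~\ref{fact:uct}, every $\O$-linear functional on $E_0^{C_4}(X)$ has this form.

For $X=S^0$, this says that the bilinear form $\theta(rr')$ maps $R$ onto its $\O$-dual. Both are free of the same rank, so the form is nondegenerate. In general, choose $y$ with $\theta(\beta\cdot y)=\theta(\phi(\beta))$ for all $\beta$. Replacing $\beta$ by $r\beta$, we find that $\theta\bigl(r(\beta\cdot y-\phi(\beta))\bigr)=0$ for all $r\in R$. Hence $\beta\cdot y=\phi(\beta)$.
\end{proof}

\section{The equivariant $E$-theory of spaces of type SWF}\label{sec:spaces}

\subsection{Numerical invariants}
A map of $G$-spectra is \emph{local} if it is an equivalence on geometric fixed points for every closed subgroup not contained in $T$. Two spectra are \emph{locally equivalent} if there are local maps in both directions. We call a finite $G$-spectrum \emph{admissible} if it is joined to $S^0$ by a zigzag of local maps between finite spectra. This class is closed under smash products and duals. For admissible $X$, the duality maps make $X\wedge DX$ locally equivalent to $S^0$.

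A space of type $\swf$ at level $s$ is a finite pointed $G$-complex $I$ such that $I^T\simeq S^{s\tR}$ and $G$ acts freely outside $I^T$. If $V$ is a sum of copies of $\tR$ and $\H$, the zigzag $S^0\leftarrow S^{-V}\to\Sigma^{-V}I$ shows that $\Sigma^{-V}I$ is admissible.

For admissible $X$, Fact~\ref{fact:loc} gives an $R$-linear map
$$\deg:E_0^{C_4}(X)\to K,$$
well defined up to sign. Up to sign, it is multiplicative and is preserved by local maps. Its image is a finitely generated $R$-module which spans $K$. The degree of a class in $E_0^G(X)$ means the degree of its restriction to $C_4$.

\begin{definition}
For an admissible spectrum $X$, we set
$$\ell(X)=\min\{\nu(\deg y)\mid y\in E_0^{C_4}(X)\},\qquad\ell_G(X)=\min\{\nu(\deg y)\mid y\in E_0^G(X)\},$$
and $\kappa_t(X)=\ell_G(DX)$.
\end{definition}

The number $\ell(X)$ is finite, and $\ell\leq\ell_G$. Lemma~\ref{lem:transfer} below shows that $\ell_G$ is finite too.

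\begin{lemma}\label{lem:basic}
The functions $\ell$ and $\ell_G$ vanish on $S^0$. Each of them has the following properties, which we state for $\ell$.
\begin{enumerate}[(a)]
\item If there is a local map $X\to X'$, then $\ell(X')\leq\ell(X)$.
\item $\ell(X\wedge X')\leq\ell(X)+\ell(X')$.
\item $\ell(\Sigma^{\tC}X)=\ell(X)-2t$ and $\ell(\Sigma^{\H}X)=\ell(X)-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The value on $S^0$ is attained by the unit. For (a), push classes forward, and for (b), multiply them. By Fact~\ref{fact:thom}, suspension by $V$ divides the set of degrees by $e(V)$, so (c) follows from \eqref{eq:euler}.
\end{proof}

\subsection{Duality and additivity}

\begin{proposition}\label{prop:dual}
Every admissible $X$ satisfies $0\leq\ell(X)+\ell(DX)\leq c$.
\end{proposition}

\begin{proof}
The lower bound follows from Lemma~\ref{lem:basic} and the local map $X\wedge DX\to S^0$.

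For the upper bound, choose $\alpha\in F$ with $\nu(\alpha)=c-\ell(X)$. For any $\beta\in E_0^{C_4}(X)$, the product $\alpha\deg\beta$ lies in $F$ and has valuation at least $c$. By \eqref{eq:c} it lies in $R$. Lemma~\ref{lem:duality} then gives $y\in E_0^{C_4}(DX)$ with $\beta\cdot y=\alpha\deg\beta$ for all $\beta$. The image of $\beta\cdot y$ in $K$ is $\pm\deg\beta\deg y$. Hence $\nu(\deg y)=\nu(\alpha)=c-\ell(X)$.
\end{proof}

\begin{proposition}\label{prop:Ups}
For admissible $X$, the limit $\Ups_t(X)=-\lim_{n}\ell(X^{\wedge n})/n$ exists and is finite. It has the following properties.
\begin{enumerate}[(a)]
\item $\Ups_t(X\wedge X')=\Ups_t(X)+\Ups_t(X')$ and $\Ups_t(DX)=-\Ups_t(X)$.
\item If there is a local map $X\to X'$, then $\Ups_t(X)\leq\Ups_t(X')$.
\item $\Ups_t(S^{\tR})=t$ and $\Ups_t(S^\H)=2$.
\item $-\Ups_t(X)\leq\ell(X)\leq c-\Ups_t(X)$.
\end{enumerate}
\end{proposition}

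\begin{proof}
The sequence $\ell(X^{\wedge n})$ is subadditive, and it is bounded below by $-\ell(DX^{\wedge n})\geq-n\ell(DX)$. So the limit exists and $-\Ups_t(X)\leq\ell(X)$. Applying Proposition~\ref{prop:dual} to $X^{\wedge n}$ and dividing by $n$ gives $\Ups_t(DX)=-\Ups_t(X)$. Lemma~\ref{lem:basic}(b) gives $\Ups_t(X\wedge X')\geq\Ups_t(X)+\Ups_t(X')$, and the same inequality for the duals gives the reverse one. This proves (a). Parts (b) and (c) follow from (a) and Lemma~\ref{lem:basic}. Finally, $\ell(X)\leq c-\ell(DX)\leq c+\Ups_t(DX)$, which completes (d).
\end{proof}

\subsection{Comparison of the two groups}

\begin{lemma}\label{lem:transfer}
There is a constant $c'$, depending only on $t$, such that $\ell_G(X)\leq\ell(\Sigma^{\tR}X)+c'$ for every admissible $X$. For $t=1$ we can take $c'=2$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:trace}
\deg\tau(y)=\pm\bigl(\deg y+\overline{\deg y}\bigr)\qquad\text{for }y\in E_0^{C_4}(\Sigma^{\tR}X).
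\end{equation}
The transfer commutes with $e$, and local maps induce isomorphisms on $E_0^{C_4}[e^{-1}]$. By naturality, it is enough to check the localized statement for $X=S^0$. There the map $S^0\to S^{\tR}$ is local, and \eqref{eq:trace} follows from Fact~\ref{fact:transfer}.

Put $m=\ell(\Sigma^{\tR}X)$, and let $s$ be the least integer with $\nu(2^s)\geq m+c$. Multiplying a class of valuation $m$ by a suitable element of \eqref{eq:c}, we obtain $y$ with $\deg y=2^s1_F$, where $1_F$ is the idempotent of $F$. The involution permutes the field factors of $K$. So the $F$-component of \eqref{eq:trace} is $\pm2^s$ or $\pm2^{s+1}$, and $c'=c+2\nu(2)$ works.

For $t=1$, the degrees form the fractional ideal $(1+i)^m\Z_2[i]$, and the involution is complex conjugation. The ideal contains $2^s$ if $m=2s$, and it contains $2^s(1+i)$ if $m=2s+1$. In both cases this element has trace $2^{s+1}$, of valuation at most $m+2$.
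\end{proof}

\begin{corollary}\label{cor:bounds}
Every admissible $X$ satisfies
$$\Ups_t(X)\leq\kappa_t(X)\leq\Ups_t(X)+c+c'-t,\qquad 0\leq\kappa_t(X)+\kappa_t(DX)\leq c+2c'-2t.$$
For $t=1$, the two constants on the right are $3$ and $4$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:Ups} and Lemma~\ref{lem:transfer},
$$\Ups_t(X)\leq\ell(DX)\leq\kappa_t(X)\leq\ell(\Sigma^{\tR}DX)+c'\leq c+\Ups_t(X)-t+c'.$$
This also gives $\kappa_t(X)+\kappa_t(DX)\geq0$. For the last inequality, we have
$$\kappa_t(X)+\kappa_t(DX)\leq\ell(\Sigma^{\tR}DX)+\ell(\Sigma^{\tR}X)+2c'=\ell(\Sigma^{\tR}DX)+\ell(\Sigma^{-\tR}X)-2t+2c'.$$
The spectra $\Sigma^{\tR}DX$ and $\Sigma^{-\tR}X$ are dual, so Proposition~\ref{prop:dual} applies.
\end{proof}

\section{Seiberg--Witten Floer $E$-theory}\label{sec:swf}

\subsection{The Floer spectrum}
The input from gauge theory consists of two facts.

\begin{fact}[{\cite{Man16}, \cite[Section 4]{Man14}}]\label{fact:swf}
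An oriented homology sphere $Y$ has a Floer spectrum $\swf(Y)=\Sigma^{-n\H}X$. Here $X=\Sigma^{-m\tC}I$ for a space $I$ of type $\swf$ at level $2m$, and $n\in\frac12\Z$ records a formal desuspension. We have $\swf(S^3)=S^0$. A smooth spin cobordism $W$ from $Y_0$ to $Y_1$ with $b_1(W)=0$ induces a local map
\begin{equation}\label{eq:cob}
\Sigma^{(p/2)\H}\swf(Y_0)\to\Sigma^{q\tR}\swf(Y_1).
\end{equation}
\end{fact}

\begin{fact}[\cite{Man16}, \cite{Sto}]\label{fact:sum}
The spectra $\swf(-Y)$ and $\swf(Y_0\#Y_1)$ are locally equivalent to $D\swf(Y)$ and $\swf(Y_0)\wedge\swf(Y_1)$, respectively.
\end{fact}

With $X$ and $n$ as in Fact~\ref{fact:swf}, we define
$$\kappa_t(Y)=\kappa_t(X)-2n,\qquad\Ups_t(Y)=\Ups_t(X)-2n.$$
By Lemma~\ref{lem:basic}(c), these numbers do not depend on the presentation of $\swf(Y)$. Let $C_t$ be the larger of the two constants in Corollary~\ref{cor:bounds}, so that $C_1=4$.

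\subsection{Cobordisms}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
For (i), recall the definition of $\kappa$ in \cite{Man14}. Let $\mathfrak I\subset R(G)$ be the image of $\tilde K_G(I)\to\tilde K_G(I^T)\cong R(G)$, and let $w=1-[\tC]$. Then $\kappa(Y)=2k-2n$, where $k$ is least such that $wf=2^kw$ for some $f\in\mathfrak I$. We have $wf=f(j)w$, where $f(j)$ is the value of the character at $j$. So these values form the ideal $2^k\Z$. By the Atiyah--Segal theorem \cite{AS}, $E_0^G(DX)$ is the completion of $\tilde K_G(I)$ at the ideal generated by $2$ and the augmentation ideal. The degree of a class is the value at $j$ of its restriction to $X^T=S^0$. Thus the degrees form the ideal $2^k\Z_2$. Since $\nu(2)=2$, we get $\kappa_1(X)=2k$.

For (ii), we arrange that $b_1(W)=0$ by surgery on loops, which does not change $p$ or $q$. If $q$ is odd, compose \eqref{eq:cob} with the inclusion into one more suspension by $\tR$. Now apply parts (a) and (c) of Lemma~\ref{lem:basic} to the dual map.

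The right-hand inequality in (iii) follows from Fact~\ref{fact:sum} and Lemma~\ref{lem:basic}(b). Together with Corollary~\ref{cor:bounds}, it gives
$$\kappa_t(Y_0)\leq\kappa_t(Y_0\#Y_1)+\kappa_t(-Y_1)\leq\kappa_t(Y_0\#Y_1)+C_t-\kappa_t(Y_1).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Applying Proposition~\ref{prop:Ups} to \eqref{eq:cob} gives \eqref{eq:main}. In particular, $\Ups_t$ is a homology cobordism invariant. It is additive by Fact~\ref{fact:sum}. Corollary~\ref{cor:bounds} gives the comparison with $\kappa_t$. That comparison, applied to $nY$, shows that $\kappa_t(nY)/n\to\Ups_t(Y)$.
\end{proof}

\section{Calculations}\label{sec:calc}

\subsection{The basic spaces}\label{sec:Xk}
Let $\C$ be the standard representation of $T$, and let $U^k:S^0\to S^{k\C}$ be the inclusion. We say that $U^k$ \emph{kills} a $T$-spectrum $N$ if $\id_N\wedge U^k$ is null. A nowhere zero section of $k\C$ over $S(l\C)$ shows that $U^k$ kills $S(l\C)_+$ for $l\leq k$. Hence $U^k$ kills $S^{\alpha\C}/S^{\beta\C}$ whenever $0\leq\alpha-\beta\leq k$.

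Let $X_k$ be the unreduced suspension of $Z_k=G\times_TS(k\C)$, with $X_0=S^0$. Equivalently, $X_k$ is the homotopy pushout of
\begin{equation}\label{eq:pushout}
S^0\longleftarrow G_+\wedge_TS^0\xrightarrow{\ U^k\ }G_+\wedge_TS^{k\C}.
\end{equation}
As a $T$-space it consists of two copies of $S^{k\C}$ glued along $S^0$. Folding the two spheres together, and collapsing the first one, gives a stable $T$-equivalence
\begin{equation}\label{eq:split}
X_k\simeq S^{k\C}\vee(S^{k\C}/S^0).
\end{equation}

Call a $G$-map $W\to W'$ \emph{$k$-split} if, as a $T$-map, it is a projection $W'\vee N\to W'$ with $N$ killed by $U^k$. Identity maps are $k$-split, and so are smash products of $k$-split maps. A $k$-split map is $k'$-split for all $k'\geq k$.

For $v=(v_1,v_2)\in\Z^2$, write $\Sph_v=S^{v_1\tC+v_2\H}$. We order $\Z^2$ coordinatewise, so there is an inclusion $\Sph_v\to\Sph_{v'}$ when $v\leq v'$. Both $\tC$ and $\H$ are complex representations, so reordering summands does not affect homotopy classes.

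For $k\geq1$ let $Q_k=X_k\wedge X_k$, the unreduced suspension of the join $Z_k*Z_k$. The projection $Z_k\to G/T$ gives a $G$-map $Z_k*Z_k\to S(\tC)$. There is also a $G$-map $Z_k*Z_k\to S(k\H)$, because the source is free, with quotient of dimension $4k-2$. Suspending these, we get local maps
$$\pi:Q_k\to\Sph_{(1,0)},\qquad\rho:Q_k\to\Sph_{(0,k)}.$$
Both restrict to the inclusions on $S^0\subset Q_k$. They become homotopic in $\Sph_{(1,k)}$, by the linear homotopy in the join $S(\tC)*S(k\H)$.

The map $\rho$ is $k$-split. Indeed, by \eqref{eq:split} we have $Q_k\simeq S^{2k\C}\vee N$ with $N$ killed by $U^k$. On the first summand $\rho$ is the suspension of a $T$-map $S(2k\C)\to S(2k\C)$, and obstruction theory shows that any such map is $T$-homotopic to the identity. So $\rho$ is split, with fiber $N$.

Let $M$ be any $G$-spectrum, and write $M(W)=\pi_0^G(M\wedge W)$ and $M_T(W)=\pi_0^T(M\wedge W)$.

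\begin{lemma}\label{lem:lift}
Let $\varrho:W\to W'$ be $k$-split, and let $y'\in M(W'\wedge X_k)$. If the image of $y'$ in $M(W'\wedge S^{\tR})$ lifts to $M(W\wedge S^{\tR})$, then $y'$ lifts to $M(W\wedge X_k)$.
\end{lemma}

\begin{proof}
The cofiber of $G_+\wedge_TS^0\to S^0$ is $S^{\tR}$. So \eqref{eq:pushout} gives an exact sequence, natural in $W$:
$$M_T(W\wedge S^{k\C})\to M(W\wedge X_k)\to M(W\wedge S^{\tR})\xrightarrow{\ \partial\ }M_T(\Sigma W\wedge S^{k\C}).$$
Here $\partial$ factors through $U^k:M_T(\Sigma W)\to M_T(\Sigma W\wedge S^{k\C})$. Let $y\in M(W\wedge S^{\tR})$ be the given lift, and split $W\simeq W'\vee N$ over $T$. The $N$-component of $\partial y$ vanishes because $U^k$ kills $N$. The $W'$-component vanishes because $\varrho y$ comes from $y'$. Thus $y$ comes from some $\tilde y\in M(W\wedge X_k)$. The difference $\varrho\tilde y-y'$ comes from $M_T(W'\wedge S^{k\C})$. Since $\varrho$ is split over $T$, we can correct $\tilde y$ to make this difference zero.
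\end{proof}

Let $\Omega\subset\Z^2$ be closed under increasing either coordinate. A \emph{system} over $\Omega$ is a family of classes $\gamma_u\in M(\Sph_u)$, $u\in\Omega$, that is compatible with the inclusions.

\begin{proposition}\label{prop:lift}
Let $1\leq k_1\leq\dots\leq k_m$ with $m\geq1$, let $v\in\Z^2$, and put
$$w_i=v+(m-i,\ k_1+\dots+k_i),\qquad 0\leq i\leq m.$$
Suppose that $(\gamma_u)$ is a system over a set containing $w_i-(1,0)$ for all $i<m$. Then some class in $M(\Sph_v\wedge Q_{k_1}\wedge\dots\wedge Q_{k_m})$ is sent to $\gamma_{w_m}$ by $\rho\wedge\dots\wedge\rho$.
\end{proposition}

\begin{proof}
We construct classes
$$y_i\in M(\Sph_{v+(m-i,0)}\wedge Q_{k_1}\wedge\dots\wedge Q_{k_i})$$
lying over $\gamma_{w_i}$, starting from $y_0=\gamma_{w_0}$. Suppose we have $y_{i-1}$. Put $k=k_i$ and $u=w_{i-1}-(1,0)=w_i-(0,k)$, and let
$$W=\Sph_{v+(m-i,0)}\wedge Q_{k_1}\wedge\dots\wedge Q_{k_{i-1}}.$$
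The maps $\rho$ give a map $W\to\Sph_u$, which is $k$-split because $k_1,\dots,k_{i-1}\leq k$.

Let $y'\in M(\Sph_u\wedge Q_k)$ be the image of $\gamma_u$ under $S^0\to Q_k$. Then $\rho y'=\gamma_{w_i}$, while $\pi y'=\gamma_{w_{i-1}}$ lifts to $y_{i-1}\in M(W\wedge S^{\tR}\wedge S^{\tR})$. Apply Lemma~\ref{lem:lift} to $W\wedge S^{\tR}\to\Sph_u\wedge S^{\tR}$. It shows that the image of $y'$ in $M(\Sph_u\wedge X_k\wedge S^{\tR})$ lifts to $M(W\wedge X_k\wedge S^{\tR})$. Apply it again, to $W\wedge X_k\to\Sph_u\wedge X_k$. We obtain a lift $y_i\in M(W\wedge Q_k)$ of $y'$, as required.
\end{proof}

\begin{proposition}\label{prop:Xk}
We have $\Ups_t(X_k)=\min(t,k)$.
\end{proposition}

\begin{proof}
We may assume $k\geq1$. The local maps $\pi$ and $\rho$ give $\Ups_t(X_k)\leq\min(t,k)$.

For the other inequality, let $M$ be the $G$-spectrum coinduced from Borel $E$-theory for $C_4$, so that $M(W)=E_0^{C_4}(W)$ for finite $W$. Fix $m\geq1$, and choose $\alpha\in F$ with
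$$\nu(\alpha)=c-2(m-1)\min(t,k).$$
Let $\Omega$ be the set of $u\in\Z^2$ with $tu_1+u_2\geq(m-1)\min(t,k)$. For $u\in\Omega$, the element $\alpha\,e(\tC)^{u_1}e(\H)^{u_2}$ of $F$ lies in $R$, by \eqref{eq:euler} and \eqref{eq:c}. Through the Thom isomorphism it defines a class $\gamma_u\in M(\Sph_u)$ of degree $\alpha$. These classes form a system by Fact~\ref{fact:thom}.

The set $\Omega$ contains $(m-1-i,ik)$ for $0\leq i<m$. So Proposition~\ref{prop:lift} gives a class of degree $\pm\alpha$ in $E_0^{C_4}(Q_k^{\wedge m})$. Hence $\ell(X_k^{\wedge2m})\leq c-2(m-1)\min(t,k)$. Divide by $2m$ and let $m\to\infty$.
\end{proof}

\subsection{Almost-rational homology spheres}
Let $Y$ be an AR homology sphere, and draw its graded root symmetrically in the plane. Let $a_0=-\bar\mu(Y)$ be the height of the highest invariant vertex. Let $r_1,a_1,\dots,r_s,a_s$ be the heights of the angles and of the non-invariant leaves that we meet when moving from the axis to the right. If there is no invariant leaf, the axis lies in an angle and $r_1=a_0$. We have $r_i\leq\min(a_{i-1},a_i)$. After a formal suspension by a multiple of $\H$, we may assume that all these numbers are nonnegative integers and that $a_0$ is even.

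\begin{fact}[{\cite[Theorem 1.2 and Section 6]{DSS}}]\label{fact:DSS}
The spectrum $\swf(Y)$ is built as follows. Start with $S^{(a_0/2)\H}$, called the zeroth leaf. For $i=1,\dots,s$, attach $G_+\wedge_TS^{a_i\C}$ along $G_+\wedge_TS^{r_i\C}$, using the linear inclusion of $S^{r_i\C}$ in the $(i-1)$st leaf. We call $S^{a_i\C}$ the $i$th leaf.
\end{fact}

This recipe defines a spectrum for any sequence $a_0,r_1,a_1,\dots,r_s,a_s$ as above. Over $T$, it is a chain of spheres, made up of the leaves and their mirror images. We will use the following observation repeatedly.
\begin{itemize}
\item[$(*)$] The inclusions of $S^{r\C}$ in two spheres of the chain are $T$-homotopic, provided that all angles between the two spheres have height at least $r$.
\end{itemize}

Put $b_0=a_0$ and $b_i=\min(r_1,\dots,r_i)$. This is the height at which the $i$th leaf meets its mirror image in the graded root. Call a sequence \emph{monotone} if the $a_i$ are increasing and the $r_i$ are nonincreasing. The next two lemmas lift to spectra the chain-level results of Dai--Manolescu \cite{DM} and Dai--Stoffregen \cite{DS}.

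\begin{lemma}\label{lem:monotone}
Let $0=i_0<i_1<\dots<i_n$ be the indices $i$ for which $a_i$ exceeds all earlier $a_j$. Then $\swf(Y)$ is locally equivalent to the spectrum $X$ of the monotone sequence $a_0,b_{i_1},a_{i_1},\dots,b_{i_n},a_{i_n}$.
\end{lemma}

\begin{proof}
To give a local map, it is enough to take the identity on the zeroth leaf, and $T$-maps on the other leaves that agree up to homotopy on the attaching spheres. To map $X$ to $\swf(Y)$, send its $l$th leaf to the $i_l$th leaf and use $(*)$.

In the other direction, for $j\geq1$ let $l(j)$ be the largest $l$ with $b_{i_l}\geq b_j$, and put $l(0)=0$. The last index $i_l\leq j$ satisfies $b_{i_l}\geq b_j$ and $a_{i_l}\geq a_j$. So we can include the $j$th leaf of $\swf(Y)$ in the $l(j)$th leaf of $X$. If $l(j)\neq l(j-1)$, then $r_j=b_j\leq b_{i_{l(j)}}$, and $(*)$ supplies the required homotopy.
\end{proof}

\begin{lemma}\label{lem:step}
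Let $X$ be the spectrum of a monotone sequence ending in $a$, and let $X'$ be that of a monotone sequence obtained by appending $r,a'$. Put $k=a-r$ and $k'=a'-r$. Then $X'\wedge X_k$ and $X\wedge X_{k'}$ are locally equivalent.
\end{lemma}

\begin{proof}
Say that a $T$-map out of $A$ is \emph{divisible by $U^k$} if it extends over $A\wedge S^{k\C}$. Such maps are closed under sums, and under composition with any map on either side. By \eqref{eq:pushout}, a $G$-map out of $A$ extends over $A\wedge X_k$ if it is divisible by $U^k$ as a $T$-map. An extension of a local map is local.

Let $g,\bar g:S^{r\C}\to X$ be the attaching maps of the new leaf and its mirror image. They are $T$-homotopic by $(*)$, and divisible by $U^k$. We claim that
$$X\simeq S^{a\C}\vee N\quad\text{over }T,$$
where $S^{a\C}$ is the last leaf and $N$ is a wedge of spectra $S^{\alpha\C}/S^{\beta\C}$ with $r\leq\beta\leq\alpha\leq a$. This follows by induction on the length of the sequence. Indeed, the claim for $X$ and the homotopy $g\simeq\bar g$ give
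$$X'\simeq S^{a'\C}\vee N',\qquad N'=N\vee(S^{a\C}/S^{r\C})\vee(S^{a'\C}/S^{r\C}).$$
Note that $U^k$ kills $N$.

Consider first the inclusion $X\to X'\wedge X_k$. Over $T$ it factors through
$$X\xrightarrow{\ U^k\ }X\wedge S^{k\C}\to X'\wedge S^{k\C}.$$
This composite vanishes on $N$. On $S^{a\C}=S^{r\C}\wedge S^{k\C}$ it is the suspension of $g:S^{r\C}\to X'$, which extends over the new leaf and so is divisible by $U^{k'}$. Hence the inclusion extends to a local map $X\wedge X_{k'}\to X'\wedge X_k$.

Conversely, define a local map $f:X'\to X\wedge X_{k'}$ to be the inclusion on $X$, and to be
$$g\wedge\id:S^{r\C}\wedge S^{k'\C}\to X\wedge S^{k'\C}$$
on the new leaf; equivariance determines it on the mirror image. We must show that $f$ is divisible by $U^k$ over $T$. Use \eqref{eq:split} to break it into two components.

The component in $X\wedge(S^{k'\C}/S^0)$ factors through $\bar g\wedge\id$, so it is divisible by $U^k$. The other component has target $X\wedge S^{k'\C}$, which is nonequivariantly $(2a'-1)$-connected. It therefore vanishes on $N'$, which is built from free $T$-cells of dimension at most $2a'-1$. On $S^{a'\C}$ it equals $g\wedge\id$, which is divisible by $U^k$. Thus $f$ extends over $X'\wedge X_k$.
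\end{proof}

Combining the two lemmas, we obtain the following.

\begin{corollary}\label{cor:decomp}
The spectrum $\swf(Y)$ is locally equivalent to
$$S^{(a_0/2)\H}\wedge\bigwedge_{l=1}^n\bigl(X_{a_{i_l}-b_{i_l}}\wedge DX_{a_{i_{l-1}}-b_{i_l}}\bigr).$$
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:AR}]
The claimed value is $\max_{0\leq i\leq s}\min(a_i,b_i+t)$. (If there is no invariant leaf, the term $i=0$ is at most the term $i=1$.) Only the indices $i_l$ matter in this maximum. By Lemma~\ref{lem:monotone} we may therefore assume that the sequence is monotone, and we induct on its length. For $s=0$ both sides equal $a_0$.

By Lemma~\ref{lem:step} and Proposition~\ref{prop:Xk}, appending $r,a'$ increases $\Ups_t$ by $\min(t,k')-\min(t,k)$. If $t\leq k$, this increase is zero, and the new term $r+t$ is at most the previous last term. If $t>k$, the old maximum is $a=r+k$ and the new one is $r+\min(t,k')$. In both cases the two sides change by the same amount.
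\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sums}]
For each summand we have $r_1=a_0<a_1$, so $\Ups_1(Y_i)=1-\bar\mu(Y_i)$. Theorem~\ref{thm:main2} gives
$$\kappa(Y_1\#\cdots\#Y_n)+\textstyle\sum\bar\mu(Y_i)\geq n.$$
The left side is even, since $\kappa$ and $\bar\mu$ both lift the Rokhlin invariant. So it is at least $2\lceil n/2\rceil$. Conversely, coning off all leaves except the zeroth, along with their mirror images, gives a local map $\swf(Y_i)\to\Sigma^{\tR}S^{(a_0/2)\H}$. Take the smash product of these maps, add one copy of $\tR$ if $n$ is odd, and apply Lemma~\ref{lem:basic}.
\end{proof}

\subsection{Explicit bounds}
The manifold $-B_k$ is $1/2$-surgery on the torus knot $T_{2,4k-1}$. It is the boundary of the handlebody given by this knot with framing $0$ and a meridian with framing $-2$. Hence $B_k$ and $-B_k$ both bound simply connected spin manifolds with form $\hyp$.

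The graded roots of these surgeries are known \cite{Nem07,Twe}. For $B_k$, the axis lies in an angle of height $0$, and the two adjacent leaves are highest leaves, of height $k$. Theorem~\ref{thm:AR} gives
\begin{equation}\label{eq:Bk}
\Ups_t(B_k)=\min(t,k),\qquad\delta(B_k)=k.
\end{equation}
In particular, \eqref{eq:main} is an equality for the above filling of $-B_k$ whenever $k\geq t$. It is also an equality for the negative definite $E_8$ plumbing, since $\Ups_t(\Sigma(2,3,5))=1$.

\begin{proof}[Proof of Corollary~\ref{cor:genus}]
Applying \eqref{eq:main} to a filling with form $q\hyp$, in both orientations, gives
$$|\Ups_t(Y)|\leq t\,|Y|.$$
The upper bounds in (a) and (c) come from boundary connected sums of the fillings above. The lower bound in (a) is the case $t=1$.

For (b), equation \eqref{eq:Bk} gives $\Ups_2(Z)=-1$ and $\Ups_1(Z)=\delta(Z)=0$. The inequality $2q\geq p+n$ is \eqref{eq:main} for $t=2$. By Theorem~\ref{thm:main2}, the even integers $\kappa(\pm nZ)$ lie between $0$ and $3$.

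For (c), let $f(t)=\sum n_k\min(t,k)$. Then $n_k=2f(k)-f(k-1)-f(k+1)$, and $|f(i)|\leq i\,|Y|$ for all integers $i\geq0$. So $|n_k|\leq4k\,|Y|$.
\end{proof}

\begin{remark}
Complexification preserves the value of a character at $j$, and realification doubles it. For this reason the KO-theoretic invariants of \cite{JLin} stay within a universal distance of $\kappa/2$. So they too are bounded on the manifolds $\pm nZ$.
\end{remark}

\section{Relation to the existence of local maps}\label{sec:optimal}

We now prove Theorem~\ref{thm:optimal}. The maps will be assembled from Proposition~\ref{prop:lift} and the following consequence of the main theorem of \cite{HLSX}.

\begin{fact}\label{fact:FM}
For every $P\geq2$ there is a stable $G$-map $S^{P\H}\to S^{(2P+4)\tR}$ whose restriction to $S^0$ is the inclusion.
\end{fact}

Put $d=(P+2,-P)$. We view this map as a local map $\phi:S^0\to\Sph_d$ whose composite with $\Sph_d\to\Sph_{(P+2,0)}$ is the inclusion.

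\begin{lemma}\label{lem:system}
Let $A=Q_{l_1}\wedge\dots\wedge Q_{l_m}$ with $m\geq0$, and let $g_A(t)=\sum_i\min(t,l_i)$. For $M=DA$ there is a system of local maps $\gamma_u:A\to\Sph_u$, over a set that contains every $u\in\Z^2$ satisfying
\begin{equation}\label{eq:region}
tu_1+u_2\geq g_A(t)+2P\qquad\text{for all real }t\geq P/(P+2).
\end{equation}
\end{lemma}

\begin{proof}
Order the factors so that $l_1\leq\dots\leq l_m$, and put $w_i=(m-i,l_1+\dots+l_i)$. Using $\rho$ on the first $i$ factors and $\pi$ on the others gives a local map $A\to\Sph_{w_i}$. Let $\Pi$ be the convex hull of the quadrants $w_i+\R_{\geq0}^2$. Its lattice points are exactly those $u$ with $u\geq w_i$ for some $i$.

For such a point $u$, define $\gamma_u$ by composing with the inclusion $\Sph_{w_i}\to\Sph_u$. The possible indices $i$ form an interval. Two consecutive indices give homotopic maps, because $\pi$ and $\rho$ agree in $\Sph_{(1,l)}$. So we have a system over $\Pi\cap\Z^2$.

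Let $\Omega_1$ be the set of lattice points in $\Pi+(0,P)$. If $u$ and $u+d$ both lie in $\Omega_1$, then $\gamma_u$ is the image of $\gamma_{u-(0,P)}$, and the defining property of $\phi$ gives
$$\phi\wedge\gamma_u=\gamma_{u+d}.$$
By convexity, $\Omega_1$ meets each set $u+\Z d$ in an interval. Therefore the formula
$$\gamma_{u+sd}=\phi^{\wedge s}\wedge\gamma_u\qquad(u\in\Omega_1,\ s\geq0)$$
gives a well-defined system of local maps over $\Omega=\Omega_1+\Z_{\geq0}\,d$.

Finally, $g_A(t)$ is the minimum of $tu_1+u_2$ on $\Pi$. So the polyhedron $\Pi+\R_{\geq0}\,d$ is cut out by the inequalities $tu_1+u_2\geq g_A(t)$ for $t\geq P/(P+2)$. If $u$ satisfies \eqref{eq:region}, then $u-(0,2P)\in\Pi+\lambda d$ for some real $\lambda\geq0$. It follows that $u-\lfloor\lambda\rfloor d\in\Omega_1$, so $u\in\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
If (ii) holds, Proposition~\ref{prop:Ups} gives $np\leq n\Ups_t(Y)+tq_n$, and (i) follows in the limit.

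Assume (i). By Corollary~\ref{cor:decomp} and Fact~\ref{fact:sum}, the spectrum $\swf(Y)$ is locally equivalent to
$$S^{(r/2)\H}\wedge\bigwedge_iX_{k_i}\wedge\bigwedge_jDX_{l_j}$$
for some integer $r$ and some positive integers $k_i,l_j$. The Lipschitz function
$$f(t)=r+\sum_i\min(t,k_i)-\sum_j\min(t,l_j)$$
equals $\Ups_t(Y)$ for rational $t\geq1$. Let $A=\bigwedge_jQ_{l_j}^{\wedge n}$ and $A'=\bigwedge_iQ_{k_i}^{\wedge n}$, so that $g_{A'}-g_A=n(f-r)$. By duality, we need a local map
$$A\to\Sph_v\wedge A',\qquad v=(q_n,\ n(r-p)).$$

Take $P=\lceil\sqrt n\,\rceil+1$. By (i) and continuity, $f(t)+tq-p\geq0$ for all real $t\geq1$. Hence $f(t)+tq-p\geq-C/P$ for all $t\geq P/(P+2)$, with $C$ independent of $n$. Since $P/(P+2)\geq1/2$, we can choose $q_n=nq+O(\sqrt n)$ so that
\begin{equation}\label{eq:qn}
t(q_n-1)+n(f(t)-p)\geq2P\qquad\text{for all }t\geq P/(P+2).
\end{equation}

Let $w_i$ be the points associated with $v$ and $A'$ in Proposition~\ref{prop:lift}. Each point $u=w_i-(1,0)$ satisfies
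$$tu_1+u_2\geq t(q_n-1)+n(r-p)+g_{A'}(t).$$
By \eqref{eq:qn}, it therefore satisfies \eqref{eq:region}. If $A'$ has no factors, the map $\gamma_v$ of Lemma~\ref{lem:system} is the one we want. Otherwise, apply Proposition~\ref{prop:lift} to the system of Lemma~\ref{lem:system}. We obtain a map $A\to\Sph_v\wedge A'$ whose composite with the local map $\rho\wedge\dots\wedge\rho$ is local. So the map is itself local.
\end{proof}

\begin{remark}\label{rem:range}
The range $t\geq1$ cannot be enlarged. Suppose that a function on admissible spectra has properties (a)--(c) of Proposition~\ref{prop:Ups} for some real $t$. Fact~\ref{fact:FM} gives $2P\leq(2P+4)t$ for all $P\geq2$, so $t\geq1$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ang} V.~Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. \textbf{12} (2008), 987--1032.

\bibitem{AS} M.~F. Atiyah and G.~B. Segal, \emph{Equivariant $K$-theory and completion}, J. Differential Geom. \textbf{3} (1969), 1--18.

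\bibitem{DLM} A.~Daemi, X.~Liu and M.~Miller Eismeier, \emph{Instantons, indefinite 4-manifolds, and Dehn surgery}, arXiv:2608.27904.

\bibitem{DHST} I.~Dai, J.~Hom, M.~Stoffregen and L.~Truong, \emph{An infinite-rank summand of the homology cobordism group}, Duke Math. J. \textbf{172} (2023).

\bibitem{DM} I.~Dai and C.~Manolescu, \emph{Involutive Heegaard Floer homology and plumbed three-manifolds}, J. Inst. Math. Jussieu \textbf{18} (2019).

\bibitem{DSS} I.~Dai, H.~Sasahira and M.~Stoffregen, \emph{Lattice homology and Seiberg--Witten Floer spectra}, arXiv:2309.01253.

\bibitem{DS} I.~Dai and M.~Stoffregen, \emph{On homology cobordism and local equivalence between plumbed manifolds}, Geom. Topol. \textbf{23} (2019).

\bibitem{EKMM} A.~Elmendorf, I.~Kriz, M.~Mandell and J.~P. May, \emph{Rings, modules, and algebras in stable homotopy theory}, Math. Surveys Monogr. 47, Amer. Math. Soc., 1997.

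\bibitem{Fes} M.~Feshbach, \emph{The transfer and compact Lie groups}, Trans. Amer. Math. Soc. \textbf{251} (1979), 139--169.

\bibitem{Fur} M.~Furuta, \emph{Monopole equation and the $\frac{11}{8}$-conjecture}, Math. Res. Lett. \textbf{8} (2001), 279--291.

\bibitem{FL} M.~Furuta and T.-J. Li, \emph{Intersection forms of spin 4-manifolds with boundary}, preprint (2013).

\bibitem{GH} P.~Goerss and M.~Hopkins, \emph{Moduli spaces of commutative ring spectra}, in: Structured ring spectra, London Math. Soc. Lecture Note Ser. 315, 2004.

\bibitem{Hak} E.~Hakamada, \emph{On intersection forms of spin 4-manifolds with AR homology sphere boundary}, arXiv:2609.35931.

\bibitem{HKR} M.~Hopkins, N.~Kuhn and D.~Ravenel, \emph{Generalized group characters and complex oriented cohomology theories}, J. Amer. Math. Soc. \textbf{13} (2000), 553--594.

\bibitem{HLSX} M.~Hopkins, J.~Lin, X.~D. Shi and Z.~Xu, \emph{Intersection forms of spin 4-manifolds and the Pin(2)-equivariant Mahowald invariant}, Commun. Amer. Math. Soc. \textbf{2} (2022); arXiv:1812.04052.

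\bibitem{HS} M.~Hovey and H.~Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. \textbf{124} (1996), 3579--3585.

\bibitem{Kuhn} N.~Kuhn, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent. Math. \textbf{157} (2004), 345--370.

\bibitem{LMS} L.~G. Lewis, J.~P. May and M.~Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem{FLin} F.~Lin, \emph{The surgery exact triangle in Pin(2)-monopole Floer homology}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem{JLin} J.~Lin, \emph{Pin(2)-equivariant KO-theory and intersection forms of spin 4-manifolds}, Algebr. Geom. Topol. \textbf{15} (2015); arXiv:1401.3264.

\bibitem{Man14} C.~Manolescu, \emph{On the intersection forms of spin four-manifolds with boundary}, Math. Ann. \textbf{359} (2014); arXiv:1305.4667.

\bibitem{Man16} C.~Manolescu, \emph{Pin(2)-equivariant Seiberg--Witten Floer homology and the triangulation conjecture}, J. Amer. Math. Soc. \textbf{29} (2016), 147--176.

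\bibitem{Mat} Y.~Matsumoto, \emph{On the bounding genus of homology 3-spheres}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{29} (1982), 287--318.

\bibitem{Nem05} A.~N\'emethi, \emph{On the Ozsv\'ath--Szab\'o invariant of negative definite plumbed 3-manifolds}, Geom. Topol. \textbf{9} (2005), 991--1042.

\bibitem{Nem07} A.~N\'emethi, \emph{Graded roots and singularities}, in: Singularities in geometry and topology, World Scientific, 2007.

\bibitem{OSS} P.~Ozsv\'ath, A.~Stipsicz and Z.~Szab\'o, \emph{Concordance homomorphisms from knot Floer homology}, Adv. Math. \textbf{315} (2017), 366--426.

\bibitem{Sto} M.~Stoffregen, \emph{Manolescu invariants of connected sums}, Proc. Lond. Math. Soc. \textbf{115} (2017); arXiv:1510.01286.

\bibitem{Stolz} S.~Stolz, \emph{The level of real projective spaces}, Comment. Math. Helv. \textbf{64} (1989), 661--674.

\bibitem{Twe} E.~Tweedy, \emph{Heegaard Floer homology and several families of Brieskorn spheres}, Topology Appl. \textbf{160} (2013).

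\bibitem{Ue22} M.~Ue, \emph{Constraints on intersection forms of spin 4-manifolds bounded by Seifert rational homology 3-spheres in terms of $\bar\mu$ and $\kappa$ invariants}, arXiv:2206.05412.

\bibitem{Ue26} M.~Ue, \emph{10/8-inequality for a spin 4-orbifold with boundary and its application}, arXiv:2611.31778.

\end{thebibliography}

\end{document}
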